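# Torsion in maximal arithmetic lattices

Claude

*Autonomous unpublished manuscript*

**Introduction**

We determine the semisimple Lie groups in which a maximal arithmetic lattice can be torsion-free. Geometrically, the question is which symmetric spaces carry an arithmetic manifold that covers no smaller orbifold.

Let $H\neq 1$ be a connected semisimple real Lie group with trivial centre and no compact factor. Let $H'$ be a group with $H\subset H'\subset \mathrm{Aut}(H)$, for instance the isometry group of the symmetric space of $H$. Arithmetic lattices are understood to be irreducible. A lattice of $H'$ is *maximal* if no discrete subgroup of $H'$ contains it properly. For arithmetic lattices to exist, all simple factors of $\mathrm{Lie}(H)\otimes\mathbb C$ must have the same Dynkin type. We assume this and call it the type of $H$. We regard $B_1$, $C_1$ and $D_3$ as being of type $A$, and $C_2$ as $B_2$.

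**Theorem 1.** *If $H$ is not of type $A$, every maximal arithmetic lattice of $H'$ contains an element of $H$ of order $2$.*

**Theorem 2.** *Suppose that $H$ is of type $B_r$, $C_r$ or $D_r$ with $r\geq 27$, and put $m=\lfloor (r-3)/24\rfloor$. Every maximal arithmetic lattice of $H'$ contains a subgroup of $H$ isomorphic to $W_m=\{\pm1\}^m\rtimes \mathfrak S_m$. In particular, any given finite group embeds in all these lattices once $r$ is large enough.*

**Theorem 3.** *If $H$ is of type $A$, there is a torsion-free cocompact arithmetic lattice $\Gamma$ of $\mathrm{Aut}(H)$ such that $\Gamma\cap H'$ is maximal in $H'$ for every $H'$. Such lattices occur in infinitely many commensurability classes.*

So torsion-free maximal arithmetic lattices exist exactly in type $A$. The order of a finite subgroup divides the index of every torsion-free subgroup of finite index, and $SO(n,1)$ is of type $A$ exactly for $n=2,3,5$. We obtain the following consequence.

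**Corollary.** *(i) There is an arithmetic real hyperbolic $n$-manifold which covers no smaller orbifold if and only if $n\in\{2,3,5\}$. Closed complex hyperbolic manifolds with this property exist in every dimension.*

*(ii) For $n\geq53$, every arithmetic real hyperbolic $n$-manifold covers an orbifold with degree divisible by $2^m m!$, where $m=\lfloor (n-5)/48\rfloor$.*

By the arithmeticity theorems of Margulis, Corlette and Gromov–Schoen, Theorems 1 and 2 apply to all maximal irreducible lattices unless $H$ is locally isomorphic to some $SO(n,1)$. We say nothing about non-arithmetic lattices of that group. The constant $24$ is not optimised.

Section 1 describes maximal lattices as stabilisers of families of facets in Bruhat–Tits buildings. This description is due to Borel, Rohlfs and Prasad ([Bo2], [R], [BP]). We give the proof because we allow $H'$ to be disconnected. It reduces the problem to finding a rational finite subgroup that is well placed at every finite place.

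Section 2 contains the local–global statement that we need. The obstruction to globalising local conjugacy classes, and the possibility of cancelling it at one place, come from the stabilisation of the trace formula, in the form given by Kottwitz [K]. In section 3 we cancel the obstruction at a place above $2$, where every involution is well placed. This proves Theorem 1, apart from type $B_2$, which needs an additional argument with class groups. Theorem 2 is proved in section 4 and Theorem 3 in section 5. In the latter, it is classical to remove roots of unity by means of a local division algebra. The remaining torsion is removed by using non-special vertices at inert places.

As far as we know, the question had been studied only in small rank. Chinburg and Friedman [CF] computed the finite subgroups of maximal arithmetic Kleinian groups in terms of the arithmetic data. Maclachlan [M] showed that $2$-torsion is very common in maximal arithmetic Fuchsian groups, and he found torsion-free examples. A few of the maximal lattices of $PU(2,1)$ that arise from fake projective planes are also torsion-free [PY]. We claim no novelty for existence in these three groups. Gelander and Slutsky [GS] bound the index of a torsion-free subgroup from above, and from below along particular sequences of lattices; Theorem 2 gives a lower bound for every maximal lattice. Finally, arithmetic hyperbolic manifolds without isometries exist in every dimension [BC]. By the corollary, outside dimensions $2,3,5$ they are nevertheless proper covers.

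## 1. Maximal lattices

### 1.1 Arithmetic lattices

Let $k$ be a number field with ring of integers $\mathfrak o$. Let $G$ be an absolutely almost simple, simply connected $k$-group, and $G_{ad}$ its adjoint group. Suppose that $H$ is identified with the product of the groups $G_{ad}(k_v)^0$, over the archimedean places $v$ at which $G(k_v)$ is not compact. The image of $G(k)$ lies in $H$, since these $G(k_v)$ are connected. The image of $G(\mathfrak o)$ is a lattice, which is cocompact if $G$ is anisotropic. The arithmetic lattices of $H'$ are the subgroups commensurable with a lattice obtained in this way.

Let $\mathcal C$ be the group of automorphisms of $G$ that are semilinear with respect to some automorphism of $k$. It contains $G_{ad}(k)$ with finite index, and it embeds in $\mathrm{Aut}(H)$. We use the following fact, cf. [Bo1].

(1) The commensurability class of the lattice determines $(k,G)$ up to isomorphism, and its commensurator in $\mathrm{Aut}(H)$ is $\mathcal C$.

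Indeed, an arithmetic subgroup of $G_{ad}(k)$ is Zariski dense in $\mathrm{Res}_{k/\mathbb Q}G_{ad}$. The $\mathbb Q$-algebra that it generates in $\mathrm{End}(\mathrm{Lie}\,H)$ is therefore $\mathrm{End}_k(\mathrm{Lie}\,G)$, from which one recovers $k$ and then $G$.

We also use strong approximation: $G(k)$ is dense in the group $G(\mathbb A_f)$ of finite adelic points ([PR], Theorem 7.12).

### 1.2 Reminders on buildings

Let $v$ be a finite place of residue characteristic $p$, and $\varpi$ a uniformiser of $k_v$. The building $\mathcal B_v$ of $G(k_v)$ is a simplicial complex on which $G_{ad}(k_v)$ acts. The following properties can be found in [T2].

(1) The group $G(k_v)$ preserves the types of vertices and is transitive on chambers. The stabiliser $P_F$ of a facet $F$ is compact and open. If $P_F\subset P_{F'}$, then $F'$ is a face of $F$.

(2) The number of chambers having a given facet as a face is congruent to $1$ modulo $p$.

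(3) A group of isometries of a building, or of a finite product of buildings, that has a bounded orbit fixes a point.

(4) If $S$ is a maximal $k_v$-split torus, every compact subgroup of $S(k_v)$ fixes the apartment of $S$ pointwise.

A subgroup of $G_{ad}(k_v)$ is *adapted* to a facet $F$ if one of its $G(k_v)$-conjugates fixes $F$ pointwise. An element is adapted if the group it generates is adapted. By (1), a group that fixes a chamber pointwise is adapted to every facet.

**Lemma.** *A finite $p$-subgroup of $G_{ad}(k_v)$ that preserves types is adapted to every facet.*

Proof. By (3) it stabilises a facet. By (2) it then stabilises a chamber. It fixes this chamber pointwise, since it preserves types. $\square$

A facet is *balanced* if its stabiliser in the group of all simplicial automorphisms of $\mathcal B_v$ is transitive on its vertices. The types of these vertices then lie in one orbit of the automorphism group of the Coxeter diagram.

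### 1.3 Stabilisers of families of facets

A model of $G$ over $\mathfrak o$ gives a hyperspecial vertex $o_v$ for almost all $v$. A family $\mathbf F=(F_v)$ of facets, indexed by the finite places, is *coherent* if $F_v=o_v$ for almost all $v$. The group $\mathcal C$ permutes the coherent families. Let $\Gamma(\mathbf F)$ be the stabiliser of $\mathbf F$. It is an arithmetic lattice, because its intersection with $G_{ad}(k)$ is cut out by a compact open subgroup of $G_{ad}(\mathbb A_f)$.

**Proposition.** *(i) Every arithmetic lattice of $H'$ attached to $(k,G)$ lies in some $\Gamma(\mathbf F)$ with all $F_v$ balanced. If it is maximal, it equals $\Gamma(\mathbf F)\cap H'$.*

*(ii) If all the $F_v$ are vertices, then $\Gamma(\mathbf F)\cap H'$ is maximal in $H'$.*

Proof. (i) Let $\Gamma$ be the lattice. By 1.1(1) it lies in $\mathcal C$. It is finitely generated, so it fixes $(o_v)_{v\mid p}$ for almost all primes $p$. For each remaining $p$ it has bounded orbits in $\prod_{v\mid p}\mathcal B_v$, hence a fixed point. Thus $\Gamma$ stabilises a coherent family.

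Choose such a family with $\sum_v\dim F_v$ minimal, and let $\Gamma_v$ be the stabiliser of the place $v$ in $\Gamma$. Suppose that $\Gamma_v$ is not transitive on the vertices of $F_v$. We can then replace $F_v$ by the face spanned by one orbit, and transport this face by $\Gamma$ to the conjugate places. This contradicts minimality, so $F_v$ is balanced. The last assertion is clear.

(ii) A discrete subgroup of $H'$ containing $\Gamma(\mathbf F)\cap H'$ contains it with finite index. By (i) it stabilises a coherent family $\mathbf F'$. The group $G(k)\cap\prod_vP_{F_v}$ maps into $\Gamma(\mathbf F)\cap H$, and it is dense in $\prod_v P_{F_v}$. Hence $P_{F_v}\subset P_{F'_v}$ for all $v$, and $\mathbf F'=\mathbf F$ by 1.2(1). $\square$

### 1.4 A criterion for containing a finite group

**Lemma.** *Let $\mathbf F$ be a coherent family and $A$ a finite subgroup of $G_{ad}(k)\cap H$. If $A$ is adapted to $F_v$ for every finite $v$, then a $G(k)$-conjugate of $A$ lies in $\Gamma(\mathbf F)\cap H$.*

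Proof. The set of $g\in G(k_v)$ such that $gAg^{-1}$ fixes $F_v$ pointwise is nonempty, and it is stable under left multiplication by $P_{F_v}$. For almost all $v$ it contains $1$. The product of these sets therefore contains a nonempty open subset of $G(\mathbb A_f)$, and this subset meets $G(k)$. $\square$

## 2. A local–global statement

### 2.1 Reminders on Galois cohomology

We use four theorems. In the first three, $L$ is a connected semisimple $k$-group.

(1) If $L$ is simply connected and $v$ is finite, then $H^1(k_v,L)=1$ (Kneser; [PR], Theorem 6.4).

(2) If $L$ is simply connected, the map $H^1(k,L)\to\prod_{v\mid\infty}H^1(k_v,L)$ is injective (Kneser, Harder, Chernousov; [PR], Theorem 6.6).

(3) For every finite place $u$, the map $H^1(k,L)\to\bigoplus_{v\neq u}H^1(k_v,L)$ is surjective. Here $\bigoplus$ denotes the families that are trivial at almost all places.

(4) A homogeneous space of $G$ whose geometric stabilisers are connected and semisimple has a $k$-point if it has a point in every completion ([Bv], section 7).

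Assertion (3) follows from [K], Theorem 1.2 and Proposition 2.6. The obstruction to globalising a family of classes is a character of the finite group $Z(\hat L)^{\mathrm{Gal}(\bar k/k)}$. The set $H^1(k_u,L)$ is dual to the larger group $Z(\hat L)^{\mathrm{Gal}(\bar k_u/k_u)}$, so a suitable class at $u$ cancels the obstruction.

### 2.2 Prescribing local orbits

**Lemma.** *Let $Y$ be a homogeneous space of $G$ with connected semisimple geometric stabilisers, and let $y_0\in Y(k)$. Let $u$ be a finite place and $S$ a finite set of finite places not containing $u$. For $v\in S$, let $y_v\in Y(k_v)$. There is $y\in Y(k)$ such that $y\in G(k_v)y_v$ for $v\in S$, and $y\in G(k_v)y_0$ for $v\notin S\cup\{u\}$.*

Proof. Let $I$ be the stabiliser of $y_0$. For a field $k'\supset k$, the orbits of $G(k')$ in $Y(k')$ correspond to the kernel of $H^1(k',I)\to H^1(k',G)$. This correspondence is compatible with extension of $k'$.

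By 2.1(3) there is a class in $H^1(k,I)$ that localises to the class of $y_v$ for $v\in S$, and that is trivial outside $S\cup\{u\}$. In particular it is trivial at the archimedean places. By 2.1(2) its image in $H^1(k,G)$ is trivial. So it is the class of a point $y\in Y(k)$. $\square$

## 3. Involutions

In this section $G$ is not of type $A$, and $\mathbf F$ is a coherent family of balanced facets. By proposition 1.3 it suffices to find an element of order $2$ in $\Gamma(\mathbf F)\cap H$. We exclude type $B_2$ until 3.4.

### 3.1 A conjugacy class

Fix a Borel pair of $G$ over $\bar k$, with the simple roots $\alpha_j$ numbered as in [Bk]. Let $\beta$ be the highest root, except in type $C_r$, where $\beta$ is the highest short root. The tables of [Bk] show that the coroot $\beta^\vee$ is a fundamental coweight $\omega_i^\vee$, with the following index.

| type | $B_r,\ C_r\ (r\geq3)$ | $D_r\ (r\geq4)$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
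|---|---|---|---|---|---|---|---|
| $i$ | 2 | 2 | 2 | 1 | 8 | 1 | 2 |

Every automorphism of the Dynkin diagram fixes the node $i$. Hence the conjugacy class $Y$ of $\gamma=\beta^\vee(-1)$ is defined over $k$. We have $\gamma^2=1$ and $\alpha_i(\gamma)=-1$, so the image of $\gamma$ in $G_{ad}$ has order $2$. We claim that

(1) the centraliser of $\gamma$ in $G$ is connected and semisimple.

Proof. It is connected and reductive because $G$ is simply connected ([St], Theorem 8.1). Its roots include $\beta$ and the $\alpha_j$ with $j\neq i$. These are linearly independent, since $\beta^\vee$ kills these $\alpha_j$ and does not kill $\beta$. So its root system has full rank. $\square$

### 3.2 Local points

**Lemma.** *The set $Y(k_v)$ is nonempty for every place $v$. If $v$ is finite, it contains an element that fixes a chamber pointwise.*

Proof. There is nothing to prove at a complex place. Let $v$ be real. Choose a generic cocharacter of a maximal torus of a maximal compact subgroup of $G(k_v)$. It is regular, and complex conjugation sends it to its inverse. It therefore defines a Borel pair $(B,T)$ with $T$ real and $\bar B$ opposite to $B$. For this pair, conjugation sends $\beta^\vee$ to $-\beta^\vee$, so $\beta^\vee(-1)$ is real.

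Let $v$ be finite. The node $i$ is distinguished in the Tits index of $G$ over $k_v$. This is clear if $G$ is quasi-split over $k_v$. The other possible indices are listed in [T1], Table II:

- in type $B_r$, all nodes except $r$ are distinguished;
- in type $C_r$, the even nodes are distinguished;
- in type $D_r$, either the nodes $1,\dots,r-2$ are distinguished, or the nodes $2,4,\dots,2s$ are, for some $s$ with $2s\geq r-3$;
- in type $E_6$, the distinguished nodes are $2,4$;
- in type $E_7$, they are $1,3,4,6$.

The Galois action fixes the node $i$. So, for a Borel pair compatible with a minimal parabolic subgroup, $\omega_i^\vee$ takes its values in a maximal split torus. Now apply 1.2(4) to $\beta^\vee(-1)$. $\square$

### 3.3 Proof of Theorem 1 outside type $B_2$

By 3.1(1), lemma 3.2 and 2.1(4), there is a point $y_0\in Y(k)$. Choose a place $u$ above $2$. Let $S$ be the finite set of finite places $v\neq u$ at which $y_0$ does not fix $F_v$ pointwise. For $v\in S$, let $y_v$ be given by lemma 3.2.

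Lemma 2.2 provides $y\in Y(k)$ that is adapted to $F_v$ for every finite $v\neq u$. We have no control over its class at $u$. But $y$ is an involution in $G(k_u)$, so it is adapted to $F_u$ by lemma 1.2. Its image lies in $H$, and lemma 1.4 completes the proof. $\square$

**Remark.** We have not used that the $F_v$ are balanced. They could be chambers at any finite number of places.

### 3.4 Type $B_2$: choice of a determinant

In type $B_2$ we use an involution whose centraliser is not semisimple. The next lemma ensures that a dyadic place can still absorb the obstruction.

**Lemma.** *There is $b\in k^\times$, positive at all real places and of even valuation at all finite places, such that $-b$ is not a square in $k_u$ for some place $u$ above $2$.*

Proof. If $-1$ is not a square at some dyadic place, take $b=1$. Suppose therefore that $-1$ is a square at every dyadic place.

Let $\Sigma\subset k^\times/k^{\times2}$ be the group of classes having even valuation at all finite places, and $\Sigma^+$ its totally positive part. Let $r_1$ and $r_2$ be the numbers of real and complex places. Let $\rho$ and $\rho^+$ be the $2$-ranks of the class group $Cl$ and of the narrow class group $Cl^+$. There are exact sequences
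$$1\to \mathfrak o^\times/\mathfrak o^{\times2}\to\Sigma\to Cl[2]\to1,$$
$$1\to\Sigma^+\to\Sigma\to\{\pm1\}^{r_1}\to Cl^+/2\to Cl/2\to1 .$$
They give $\dim\Sigma=r_1+r_2+\rho$ and $\dim\Sigma^+=r_2+\rho^+$.

If the lemma were false, every element of $\Sigma^+$ would be a square at every dyadic place. The square roots of these elements would then generate an everywhere unramified extension, so that $r_2+\rho^+\leq\rho$. Since $\rho\leq\rho^+$, we would have $r_2=0$ and $\rho^+=\rho$. But $k(\sqrt{-1})/k$ is then unramified at the finite places and ramified at the real places, which gives $\rho^+>\rho$. This is a contradiction. $\square$

### 3.5 Type $B_2$: the finite places

Write $G=\mathrm{Spin}(V)$ and $G_{ad}=SO(V)$, where $V$ is a quadratic space of dimension $5$. For a nondegenerate plane $W$, let $\gamma_W$ act by $-1$ on $W$ and by $1$ on $W^\perp$. Its spinor norm is $\det W$. Fix $b$ and $u$ as in lemma 3.4, and let $v$ be a finite place. We prove three assertions.

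(1) Two isometric nondegenerate planes of $V_v$ are conjugate under $G(k_v)$.

Proof. By Witt's theorem they are conjugate under $O(V_v)$. The determinant and the spinor norm can be corrected by an element of $O(W^\perp)$, because $W^\perp$ has dimension $3$ ([O], 91:6). $\square$

(2) If $\det W=b$, then $\gamma_W$ preserves types.

Proof. The space $V_v$ contains a hyperbolic plane. Let $t$ act on this plane with eigenvalues $a,a^{-1}$, where $a$ is a unit in the square class of $b$, and trivially on its complement. By 1.2(4), $t$ preserves types. The element $\gamma_Wt$ has trivial spinor norm, so it comes from $G(k_v)$ and preserves types too. $\square$

(3) If $v$ is odd, there are $c_v\in k_v^\times$ and a plane $W\simeq c_v\langle1,b\rangle$ in $V_v$ such that $\gamma_W$ fixes $F_v$ pointwise. For almost all $v$ we may take $c_v=1$.

Proof. If $G$ is split over $k_v$, the Coxeter diagram is $\tilde C_2$. The balanced facet $F_v$ is then a vertex or an edge joining two special vertices. If $G$ is not split, $\mathcal B_v$ is a tree with valencies $q+1$ and $q^2+1$, where $q$ is the order of the residue field. Then $F_v$ is a vertex.

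In the description of $\mathcal B_v$ by norms on $V_v$ [BT], the barycentre of each of these facets corresponds to a lattice $L$ with $\varpi L^\#\subset L\subset L^\#$, where $L^\#$ is the dual lattice. The barycentre is fixed by $SO(L)$.

Write $L=L_0\perp L_1$, with $L_0$ unimodular and $L_1$ a unimodular lattice whose form is multiplied by $\varpi$. One of the two has rank at least $3$. Since $v$ is odd, unimodular lattices are classified by rank and determinant ([O], 92:1). So this component has an orthogonal summand spanning a plane $W\simeq c_v\langle 1,b\rangle$, with $c_v=1$ or $\varpi$. For almost all $v$ we have $L=L_0$ and $c_v=1$.

The element $\gamma_W$ lies in $SO(L)$, so it stabilises $F_v$. By (2) it fixes $F_v$ pointwise. $\square$

### 3.6 End of the proof of Theorem 1

We choose $c_v\in k_v^\times$ at each place.

- At an odd finite place, take $c_v$ as in 3.5(3).
- At a real place, choose $c_v=\pm1$ so that the definite plane $c_v\langle1,b\rangle$ embeds in $V_v$.
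- At the complex places and at the dyadic places other than $u$, take $c_v=1$.

The Hilbert symbol $(c_v,-b)_v$ is $1$ for almost all $v$. Since $-b$ is not a square in $k_u$, we can choose $c_u$ so that $\prod_v(c_v,-b)_v=1$. By [O], 71:19, there is $c\in k^\times$ with $(c,-b)_v=(c_v,-b)_v$ for all $v$. Then $c\langle1,b\rangle\simeq c_v\langle1,b\rangle$ over each $k_v$.

Over a $p$-adic field every plane embeds in every space of dimension $5$. Hence $c\langle1,b\rangle$ embeds in $V$ at all places. By the Hasse–Minkowski theorem it is isometric to a plane $W\subset V$ ([O], 63:21 and 66:3).

At the odd places, $\gamma_W$ is adapted to $F_v$ by 3.5(1) and (3). At the dyadic places it is adapted by 3.5(2) and lemma 1.2. At the real places it is a rotation of a definite plane, so $\gamma_W\in H$. We conclude by lemma 1.4. $\square$

## 4. Signed permutation groups

### 4.1 Setting

Let $G$ be of type $B_r$, $C_r$ or $D_r$ with $r\geq27$, and put $m=\lfloor(r-3)/24\rfloor$. Let $\mathbf F$ be a coherent family of balanced facets. The group $G$ is the simply connected cover of $SU(V,h)$, where $V$ is a free module over an algebra $D$ ([PR], section 2.3).

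- In type $B_r$, $D=k$ and $V$ is a quadratic space of dimension $2r+1$.
- In types $C_r$ and $D_r$, $D$ is a quaternion algebra, possibly split, with its canonical involution. The module $V$ has rank $r$, and $h$ is hermitian in type $C_r$ and skew-hermitian in type $D_r$.

At a place $v$, let $\Delta$ be the division algebra Brauer equivalent to $D_v$. Morita equivalence turns a space $U$ over $D_v$ into a space $U'$ over $\Delta$. It doubles the rank if $D_v$ is a matrix algebra. It commutes with tensoring by a quadratic space.

Choose a nondegenerate free submodule $V_1\subset V$ of rank one. At a real place where $V'_v$ is quadratic over $\mathbb R$ or hermitian over $\mathbb H$, we require $V'_{1,v}$ to be definite, with a sign that occurs in at least half of the signature of $V'_v$. These conditions on a generator of $V_1$ are open and nonempty, so they can be met by weak approximation.

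Give $N=k^m\otimes k^8$ the sum-of-squares form, and put $U=N\otimes V_1$. Let $W_m$ act on $k^m$ by signed permutations. This defines an embedding $W_m\subset SO(N)$.

Let $Y$ be the variety of isometric embeddings $U\to V$. A point $y\in Y$ defines a homomorphism $\rho_y:SO(N)\to SU(V)$, acting trivially on the orthogonal complement of $y(U)$. For $g\in G$ we have $\rho_{gy}=g\rho_yg^{-1}$. By Witt's theorem,

(1) $Y$ is homogeneous under $G$, and its geometric stabilisers are simply connected.

Indeed, they are the spin or symplectic groups of the orthogonal complement. We also have

(2) $Y(k_v)\neq\emptyset$ for every archimedean $v$.

If $V'_v$ has a signature, then $U'_v$ is definite of the chosen sign, and its dimension is less than half that of $V'_v$. In the other cases, forms are classified by their dimension.

### 4.2 The finite places

**Lemma.** *For every finite place $v$, there is $y\in Y(k_v)$ such that $\rho_y(W_m)$ fixes $F_v$ pointwise.*

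Proof. Let $s$ be the Witt index of $V'_v$. Anisotropic forms have dimension at most $4$ if $\Delta=k_v$, and at most $3$ otherwise. So $s\geq r-2$ in the first case and $s\geq(r-3)/2$ in the second.

The sum of eight squares is hyperbolic over $k_v$. Hence $(k_v^8\otimes V_1)'$ is a hyperbolic space. Its Witt index $t$ is $8$ if $D_v$ is a matrix algebra and $4$ otherwise. In all cases,

(1) $s\geq12$, the integer $t$ is even, and $tm\leq s/3$.

Choose a chamber $C$ having $F_v$ as a face. It lies in the apartment defined by some Witt basis $e_{\pm1},\dots,e_{\pm s}$ of $V'_v$. Let $\epsilon_1,\dots,\epsilon_s$ be the corresponding coordinates.

The walls of $C$ through a special vertex are parallel to the walls of a Weyl chamber. After renumbering the basis, $s-1$ of them therefore have directions $\epsilon_a=\epsilon_{a+1}$, for $1\leq a<s$. They form a path in the Coxeter diagram, which is of type $\tilde B_s$, $\tilde C_s$ or $\tilde D_s$.

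An orbit of the automorphism group of this diagram meets the path in at most two nodes. Indeed, the only orbit with more than two elements consists of the four extremal nodes of $\tilde D_s$. Since $F_v$ is balanced, it lies on all but at most two of these $s-1$ walls. We deduce that

(2) there is an interval $J\subset\{1,\dots,s\}$ with $|J|\geq s/3$ such that $F_v$ lies on the wall of index $a$ whenever $a,a+1\in J$.

Put $E=\bigoplus_{a\in J}e_a\Delta$ and $E^*=\bigoplus_{a\in J}e_{-a}\Delta$. Let $SL(E)$ act dually on $E^*$ and trivially on $(E\oplus E^*)^\perp$. This action lifts to $G$, and identifies $SL(E)$ with the isotropic simple factor of a Levi subgroup.

The translates of our apartment under $SL(E)$ form the product of the building of $SL(E)$ with an affine space on which $SL(E)$ acts trivially. By (2), a point of $F_v$ projects to a point lying on $|J|-1$ independent walls of that building, that is, to a vertex. The stabiliser of a vertex is $SL(\Lambda)$ for a lattice $\Lambda\subset E$ over the maximal order of $\Delta$. Therefore

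(3) $SL(\Lambda)$ fixes $F_v$ pointwise.

By (1) and (2) we can identify $k_v^m\otimes\Delta^t$ with the span of the first $tm$ vectors of a basis of $\Lambda$. The space $U'_v$ is, $W_m$-equivariantly, the hyperbolic space on $k_v^m\otimes\Delta^t$. Using the dual basis of $E^*$, we obtain an isometric embedding $y:U'_v\to E\oplus E^*$.

Each element of $\rho_y(W_m)$ acts on the basis of $\Lambda$ by a signed permutation matrix. This matrix has determinant $1$ because $t$ is even. So $\rho_y(W_m)$ lies in the image of $SL(\Lambda)$, and (3) applies. $\square$

### 4.3 Proof of Theorem 2

By 4.1(2) and lemma 4.2, $Y$ has points everywhere locally. By 4.1(1) and 2.1(4), it has a rational point $y$. By 4.1(1) and 2.1(1), the group $G(k_v)$ is transitive on $Y(k_v)$ for every finite $v$. Lemma 4.2 then shows that $\rho_y(W_m)$ is adapted to $F_v$.

The group $\rho_y(W_m)$ injects into $G_{ad}(k)$, since it acts trivially on a nonzero subspace of $V$. Its image lies in $H$, since $SO(N)(k_v)$ is connected at every archimedean place. Lemma 1.4 and proposition 1.3(i) give the theorem. $\square$

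## 5. Type $A$

Let $H$ be of type $A_{n-1}$. By proposition 1.3(ii), it suffices to construct an anisotropic group $G$ and a coherent family of vertices $\mathbf F$ such that $\Gamma(\mathbf F)$ is torsion-free. We assume $n\geq3$ until 5.5.

### 5.1 Choice of fields and places

Each simple factor of $H$ is the identity component of $PGL_n(\mathbb R)$, $PGL_{n/2}(\mathbb H)$, $PU(a,b)$ or $PGL_n(\mathbb C)$. Choose a number field $k$ with one complex place for each factor of the last kind, one real place for each other factor, and one further real place $w_0$. Choose a quadratic extension $K/k$ that is split at the real places attached to factors of the first two kinds, and non-split at the other real places. Write $z\mapsto\bar z$ for its conjugation, and $K_v=K\otimes_kk_v$.

Let $\zeta_\ell$ denote a primitive $\ell$-th root of unity. Only finitely many primes $\ell$ satisfy $[K(\zeta_\ell):K]\leq n$. Choose a rational prime $p$ that splits completely in $K(\zeta_\ell)$ for all these $\ell$, and a place $v_1$ of $k$ above $p$. Choose also a finite place $u$ inert in $K$. Let $S$ consist of $u$, $v_1$, the places dividing $2n$ and the finite places ramified in $K$.

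We define finite groups $\Sigma_\ell$.

- For an odd prime $\ell$ dividing $n$, $\Sigma_\ell\subset K^\times/K^{\times\ell}$ consists of the classes $a$ with $a\bar a\in K^{\times\ell}$ whose valuation is divisible by $\ell$ at every finite place not above $S$.
- The group $\Sigma_2\subset k^\times/k^{\times2}$ consists of the classes having even valuation at the finite places outside $S$.

**Lemma.** *There is a finite set $T$ of finite places outside $S$, all inert in $K$, with the following properties.*

*(i) For $\ell$ odd, each nontrivial $a\in\Sigma_\ell$ fails to be an $\ell$-th power in $K_v$ for some $v\in T$.*

*(ii) Each nontrivial $a\in\Sigma_2$ fails to be a square in $k_v$ for some $v\in T$.*

Proof. We treat each $a$ separately. For (ii), some element of $\mathrm{Gal}(K(\sqrt a)/k)$ is nontrivial on both $K$ and $k(\sqrt a)$. Chebotarev's theorem provides $v$.

For (i), let $\alpha^\ell=a$ and $M=K(\zeta_\ell,\alpha)$. This field is Galois over $k$, because $\bar a\in a^{-1}K^{\times\ell}$. It has degree $\ell$ over $K(\zeta_\ell)$, because $[K(\zeta_\ell):K]$ is prime to $\ell$. Let $\sigma$ generate $\mathrm{Gal}(M/K(\zeta_\ell))$, and let $c$ be a complex conjugation at $w_0$.

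The element $c$ inverts $\zeta_\ell$ and sends $\alpha$ into $\alpha^{-1}K(\zeta_\ell)$. Hence it commutes with $\sigma$. Choose $v\notin S$, unramified in $M$, with Frobenius element $c\sigma$. This place is inert in $K$. The Frobenius element over $K_v$ is $(c\sigma)^2=\sigma^2$, which fixes no $\ell$-th root of $a$. $\square$

### 5.2 The group and the vertices

Apply 2.1(3) to the quasi-split adjoint unitary group in $n$ variables attached to $K/k$. We obtain a group $G$ with the following localisations away from $u$.

- At the archimedean places, $G$ gives the factors of $H$ and is compact at $w_0$.
- At $v_1$, it is $SL_1$ of a division algebra of degree $n$.
- At $v\in T$, it is the special unitary group of the hermitian form $\langle1,\dots,1,\varpi\rangle$.
- At the other finite places, it is quasi-split.

Thus $G=SU(D,*)$, where $D$ is a central simple $K$-algebra of degree $n$ with a unitary involution $*$. The algebra $D$ is a division algebra at the places above $v_1$. We have
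$$G_{ad}(k)=\{x\in D^\times:\ x^*x\in k^\times\}/K^\times .$$

For $v\in T$, let $L_v$ be the standard lattice of the form above, so that $L_v^\#/L_v$ has length one. Let $F_v$ be the corresponding vertex. For $v\notin S\cup T$, let $F_v$ be a hyperspecial vertex, equal to $o_v$ for almost all $v$. For $v\in S$, let $F_v$ be any vertex.

At each finite $v\notin S$ the algebra $D\otimes_k k_v$ is a matrix algebra over $K_v$. We claim that

(1) for such $v$ there is a lattice $L_v\subset K_v^n$ such that every similitude fixing $F_v$ lies in $K_v^\times\,GL(L_v)$.

Proof. This is clear at a hyperspecial vertex. For $v\in T$, the similitude permutes the lattices $\varpi^iL_v$ and $\varpi^iL_v^\#$. It cannot interchange the two families, because $L_v^\#/L_v$ has length $1$ and $L_v/\varpi L_v^\#$ has length $n-1\neq1$. $\square$

### 5.3 The commensurator

We have

(1) $\mathcal C=G_{ad}(k)$.

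Proof. Hermitian forms in at least three variables over a $p$-adic field are isotropic. So $v_1$ is the only finite place at which $G$ is anisotropic. The automorphism of $k$ induced by an element of $\mathcal C$ therefore fixes $v_1$. Since $k_{v_1}=\mathbb Q_p$, it is trivial.

An outer $k$-automorphism of $G$ would make the division algebra at $v_1$ isomorphic to its opposite. This is impossible, as its class has order $n\geq3$ in the Brauer group. $\square$

### 5.4 Absence of torsion

**Proposition.** *The group $\Gamma(\mathbf F)$ is torsion-free.*

Proof. Suppose that it contains an element of prime order $\ell$. By 5.3(1) this element is represented by a similitude $x\in D^\times\setminus K$ with $x^\ell=a\in K^\times$. We first show that

(1) $a\notin K^{\times\ell}$, and $\ell$ divides $n$.

If $a$ is an $\ell$-th power, we may rescale $x$ so that $x^\ell=1$. Then $K(x)\simeq K(\zeta_\ell)$, and this field has degree at most $n$ and greater than $1$ over $K$. For $w$ above $v_1$, the algebra $K(x)\otimes_KK_w$ lies in a division algebra, so it is a field. But $w$ splits completely in $K(\zeta_\ell)$, which is a contradiction. The second assertion follows from the first and from $\mathrm{Nrd}(x)^\ell=a^n$.

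By 5.2(1), the valuation of $a$ is divisible by $\ell$ at every finite place not above $S$. For $v\in T$, write $x=\varpi^ix_0$ with $x_0\in GL(L_v)$. The multiplier of $x_0$ is a unit, so $x_0$ preserves $L_v^\#$. It acts on the line $L_v^\#/L_v$ by a scalar $\mu_v$ in the residue field of $K_v$, and

(2) $a\varpi^{-i\ell}$ is a unit with reduction $\mu_v^\ell$.

Suppose that $\ell$ is odd. We have $a\bar a=(x^*x)^\ell$, so $a$ defines an element of $\Sigma_\ell$, which is nontrivial by (1). By (2) and Hensel's lemma, $a$ is an $\ell$-th power in $K_v$ for every $v\in T$. This contradicts lemma 5.1(i).

Suppose that $\ell=2$. Then $x^*=\varepsilon x$, where $\varepsilon=x^*x/a\in K^\times$. Applying $*$ again gives $\varepsilon\bar\varepsilon=1$. Write $\varepsilon=z/\bar z$ and replace $x$ by $zx$. We now have $x^*=x$ and $a=x^*x\in k^\times$. Since $K/k$ is unramified at the finite places outside $S$, the element $a$ defines a class in $\Sigma_2$, which is nontrivial by (1).

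For $v\in T$, the element $x_0$ is self-adjoint, and $L_v^\#/L_v$ is a nondegenerate hermitian line. Hence $\mu_v$ lies in the residue field of $k_v$. By (2), $a$ is a square in $k_v$ for every $v\in T$. This contradicts lemma 5.1(ii). $\square$

### 5.5 The case $n=2$

Here $H=PSL_2(\mathbb R)^e\times PSL_2(\mathbb C)^f$. The proof of 5.2(1) fails for $n=2$, and we use signs at real places instead.

Let $k_0=\mathbb Q(y)$, where $y^3-4y-1=0$. This cubic field is totally real. The element $y$ is a unit, positive at one place and negative at the other two. Moreover,

(1) $k_0(\sqrt y)/k_0$ is unramified at every finite place.

This is clear at the odd places. For the dyadic places, note that $y$ is the square of the sum of two roots of $X^4-X+1$, a polynomial of odd discriminant $229$.

Put $d=e+2f+1$. By weak approximation, choose an extension $k/k_0$ of degree $d$ with the following archimedean places.

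- Above the place where $y>0$, it has $e+1$ real places and $f$ complex places.
- Above the other two places, it has only real places, $2d$ in all.

Fix real places $w_+$ and $w_-$ of $k$ at which $y$ is positive and negative respectively.

Let $\Sigma\subset k^\times/k^{\times2}$ be the group of classes having even valuation at all finite places. It contains $y$. Let $M$ be the finite abelian extension of $k$ generated by the square roots of the elements of $\Sigma$ and by the $\zeta_\ell$ with $[k(\zeta_\ell):k]=2$. Let $c_\pm\in\mathrm{Gal}(M/k)$ be the complex conjugations at $w_\pm$. By Chebotarev's theorem, choose a finite place $v_1$, unramified in $M$, with Frobenius element $c_+c_-$ and with $k_{v_1}=\mathbb Q_p$.

Let $D$ be the quaternion algebra over $k$ ramified exactly at $v_1$, at $w_+$, and at the $2d$ places where $y<0$. Put $G=SL_1(D)$, and let $\mathbf F$ be any coherent family of vertices. The Lie group attached to $G$ is $H$. As in 5.3, an element of $\mathcal C$ fixes $v_1$ and so acts trivially on $k$. Hence $\mathcal C=D^\times/k^\times$.

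**Proposition.** *The group $\Gamma(\mathbf F)$ is torsion-free.*

Proof. Let $x\in D^\times\setminus k$ represent an element of prime order $\ell$, and put $a=x^\ell\in k^\times$. The quadratic field $k(x)$ is non-split at every place where $D$ ramifies.

Suppose that $\ell$ is odd. The relation $\mathrm{Nrd}(x)^\ell=a^2$ shows that $a$ is an $\ell$-th power, so $k(x)\simeq k(\zeta_\ell)\subset M$. Both $c_+$ and $c_-$ invert $\zeta_\ell$. Hence $v_1$ splits in $k(x)$, a contradiction.

Suppose that $\ell=2$. Then $a$ is negative at $w_+$ and at the $2d$ places where $y<0$. At each finite place $v\neq v_1$, the element $x$ fixes a vertex, so $a$ has even valuation. By (1), the Hilbert symbol $(a,y)_v$ is $1$ at these places. It is $-1$ at exactly $2d$ archimedean places. The product formula gives $(a,y)_{v_1}=1$.

The place $v_1$ is inert in $k(\sqrt y)$, since $c_+$ fixes $\sqrt y$ and $c_-$ does not. So $a$ has even valuation at $v_1$ as well, and $a\in\Sigma$. Both $c_+$ and $c_-$ send $\sqrt a$ to $-\sqrt a$. Hence $v_1$ splits in $k(\sqrt a)=k(x)$, again a contradiction. $\square$

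### 5.6 End of the proof of Theorem 3

In both constructions, $G$ is anisotropic and $\Gamma(\mathbf F)$ is torsion-free. By proposition 1.3(ii), $\Gamma(\mathbf F)\cap H'$ is maximal in $H'$ for every $H'$.

The prime $p$ is the residue characteristic of the only finite place at which $G$ is anisotropic. By 1.1(1) it is an invariant of the commensurability class. There are infinitely many choices for $p$, and the theorem follows. $\square$
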